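\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\Car}{\mathscr C}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Di}{\operatorname{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The Dirichlet problem and the Riesz transform in $\HH^n$]{Solvability of the Dirichlet and Poisson problems in chord-arc domains of the Heisenberg groups, with applications to the Riesz transform}
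\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every chord-arc domain of the Heisenberg group $\HH^n$, $n\geq2$, and in particular above every intrinsic Lipschitz graph, the harmonic measure of the sub-Laplacian is an $A_\infty$ weight. Hence the Dirichlet problem is solvable in $L^q$ for large $q$. We then estimate the solutions of the Poisson problem with data in Carleson spaces, and deduce that the Heisenberg Riesz transform is bounded in $L^2$ on the boundary of any such domain.

In $\HH^1$, Dahlberg's theorem is false. For all $n\geq1$ we show that the Dirichlet problem is solvable in some $L^q$ on both sides of an intrinsic Lipschitz graph if and only if the graph satisfies the strong geometric lemma. With the examples of Chousionis, Li and Young, this yields an intrinsic Lipschitz graph domain in $\HH^1$ where the Dirichlet problem is solvable in no $L^q$ with $q<\infty$.
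\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two theorems underlie the study of harmonic functions near a Euclidean Lipschitz graph: harmonic measure is an $A_\infty$ weight \cite{Dah}, and the Riesz transform is bounded in $L^2$ \cite{CMM}. Both extend to chord-arc domains \cite{DJ,Se2}. In the Heisenberg group $\HH^n$ the Laplacian gives way to the sub-Laplacian $L$, and Lipschitz graphs to the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSS}. It is natural to ask whether the two theorems survive. The positive results that we know of assume that the boundary is smooth, or that it has extra regularity in the vertical direction, and the Riesz transform can be unbounded when $n=1$ \cite{CLY2}.

In this paper we decide Dahlberg's theorem for intrinsic Lipschitz graphs in every dimension, and we settle the remaining dimensions for the Riesz transform:
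\begin{itemize}
\item for $n\geq2$, harmonic measure is an $A_\infty$ weight in every chord-arc domain (Theorem \ref{thm.dir});
\item for $n\geq2$, the Riesz transform is bounded on the boundary of every chord-arc domain (Theorem \ref{thm.riesz});
\item for $n=1$, Dahlberg's theorem fails (Corollary \ref{cor.h1}), and the obstruction is the failure of the strong geometric lemma (Theorem \ref{thm.char}).
\end{itemize}

One step in the proof of Theorem \ref{thm.riesz} uses an idea from the work of Mourgoglou, Poggi and Tolsa \cite{MPT} on the Euclidean regularity problem. They replace an exact solution by a function that solves the equation up to an error of Carleson type. They control such errors through the Poisson problem and the duality between non-tangential maximal functions and Carleson functionals. We apply this scheme to the truncated adjoint Riesz transform, regarded as a function on the whole domain.

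\subsection{Definitions and main results}

Let $J$ be multiplication by $i$ in $\R^{2n}=\mathbb C^n$. The group $\HH^n$ is $\R^{2n}\times\R$ with the product $(z,t)(z',t')=(z+z',t+t'+\frac12Jz\cdot z')$. The left-invariant fields $X_j=\partial_{z_j}+\frac12(Jz)_j\partial_t$ and $T=\partial_t$ satisfy
\begin{equation}\label{eq.comm}
[X_j,X_k]=-J_{jk}T,\qquad [X_j,T]=0,\qquad 1\leq j,k\leq 2n.
\end{equation}
We write $\nabla=(X_1,\dots,X_{2n})$, $\nabla^2=(X_jX_k)_{j,k}$, $\dv V=\sum_jX_jV_j$ and $L=\dv\nabla$. A function $u$ is \emph{harmonic} if $Lu=0$. Balls and Hausdorff measures refer to the metric $d(x,y)=\|y^{-1}x\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$. The homogeneous dimension is $Q=2n+2$, and the fundamental solution of $-L$ is $\Gamma(x,y)=c_n\,d(x,y)^{2-Q}$ \cite{Fo}.

Given a domain $\Omega$, we put $\Sigma=\partial\Omega$, $\sigma=\m H^{Q-1}|_\Sigma$, $\delta(x)=\dist(x,\Sigma)$ and $\Delta(\xi,r)=B(\xi,r)\cap\Sigma$. We always assume that $\Omega$ is bounded or that $\Sigma$ is unbounded.

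\begin{definition}\label{def.cad}
$\Omega$ is a \emph{chord-arc domain} if there is $C_0$ such that, for all $\xi\in\Sigma$ and $0<r<\diam\Sigma$:
\begin{enumerate}
\item[(a)] $C_0^{-1}r^{Q-1}\leq\sigma(\Delta(\xi,r))\leq C_0r^{Q-1}$;
\item[(b)] $B(\xi,r)\cap\Omega$ and $B(\xi,r)\setminus\overline\Omega$ each contain a ball of radius $r/C_0$;
\item[(c)] any $x,x'\in\Omega$ are joined by a horizontal curve in $\Omega$ of length at most $C_0d(x,x')$, all of whose points $y$ satisfy $C_0\delta(y)\geq\min\{d(y,x),d(y,x')\}$.
\end{enumerate}
\end{definition}

Conditions (b) and (c) say that $\Omega$ is NTA.

\begin{definition}
Let $a\in\R^{2n}$ be a unit vector and $0<\lambda<1$. A set $\Lambda$ is an \emph{intrinsic $\lambda$-Lipschitz graph} if it meets each line $\{x\cdot(sa,0):s\in\R\}$ exactly once, and
\begin{equation}\label{eq.cone}
|a\cdot(z-z')|\leq\lambda\,d(x,x')\qquad\text{for all }x=(z,t),\ x'=(z',t')\text{ in }\Lambda.
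\end{equation}
\end{definition}

Both sides of such a graph are chord-arc domains (Appendix \ref{sec.graph}). So are bounded Euclidean $C^{1,1}$ domains, with or without characteristic points \cite{MM,CG2}.

By an \emph{affine function} we mean $P(z,t)=a\cdot z+b$. It is \emph{normalized} if $|a|=1$, and then $|P|$ is the distance to the vertical hyperplane $\{P=0\}$. For $s=1,2$ set
\[
\beta_s(\xi,r)=\inf_{P\text{ normalized}}\Big(r^{1-Q}\int_{\Delta(\xi,r)}\Big(\frac{|P|}r\Big)^s\,d\sigma\Big)^{1/s}.
\]
We say that $\Sigma$ satisfies the \emph{strong geometric lemma} $(\mathrm{SGL}_s)$ if
\begin{equation}\label{eq.sgl}
\int_0^R\int_{\Delta(\xi,R)}\beta_s(\zeta,r)^2\,d\sigma(\zeta)\frac{dr}r\leq CR^{Q-1}\qquad\text{for all }\xi\in\Sigma,\ R>0.
\end{equation}
Clearly $(\mathrm{SGL}_2)$ implies $(\mathrm{SGL}_1)$.

\subsubsection{The Dirichlet and Poisson problems}

Let $\omega^x$ and $G$ be the harmonic measure and the Green function of $\Omega$. For $\xi\in\Sigma$ define the cone $\gamma(\xi)=\{x\in\Omega:d(x,\xi)<2\delta(x)\}$, the non-tangential maximal function $\m Nu(\xi)=\sup_{\gamma(\xi)}|u|$, and the Carleson functional
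\[
\Car F(\xi)=\sup_{r>0}r^{1-Q}\int_{B(\xi,r)\cap\Omega}|F|\,dx.
\]
We call $F$ a \emph{Carleson function} if $\Car F$ is bounded. The Hardy--Littlewood operator of $\sigma$ is denoted by $\m M$. We say that $(\Di_q)$ \emph{is solvable in} $\Omega$ if $u(x)=\int f\,d\omega^x$ satisfies $\|\m Nu\|_{L^q(\sigma)}\leq C\|f\|_{L^q(\sigma)}$ for all $f\in C_c(\Sigma)$.

\begin{theorem}\label{thm.dir}
Let $\Omega\subset\HH^n$ be a chord-arc domain. Assume that $n\geq2$, or that $n=1$ and $\Sigma$ satisfies $(\mathrm{SGL}_1)$. Then $\omega^x$ and $\sigma$ are mutually absolutely continuous, and there are $p>1$ and $C$ such that $k^x=d\omega^x/d\sigma$ satisfies
\begin{equation}\label{eq.rh}
\Big(\fint_{\Delta(\xi,r)}(k^x)^p\,d\sigma\Big)^{1/p}\leq C\fint_{\Delta(\xi,r)}k^x\,d\sigma\qquad\text{whenever }x\in\Omega\setminus B(\xi,Cr).
\end{equation}
Moreover, $(\Di_q)$ is solvable for all $q\in(p',\infty)$. The constants $p$ and $C$ depend only on $n$, $C_0$ and, if $n=1$, the constant in \eqref{eq.sgl}.
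\end{theorem}

The proof rests on a function $D\approx\delta$ which solves a Poisson equation $LD=H+\dv V$, where $H$ and $|V|^2/\delta$ are Carleson functions. The $\beta$ numbers bound $LD$ only to first order. The quadratic bound for $H$ comes from a Bochner identity, in which the commutator terms turn out to have the same form as the others.

The next result is the subelliptic version of the Poisson--Dirichlet estimate in \cite{MPT}.

\begin{theorem}\label{thm.poisson}
Under the hypotheses of Theorem \ref{thm.dir}, for every measurable $H$, every $\xi\in\Sigma$ and every $x\in\gamma(\xi)$,
\[
\int_\Omega G(x,y)|H(y)|\,dy\lesssim\delta(x)^2\|H\|_{L^\infty(B(x,\delta(x)/2))}+\m M\big(\Car(\delta H)^{p'}\big)(\xi)^{1/p'}.
\]
In particular, the Green potential of $H$ is bounded if $\delta^2H$ is bounded and $\delta H$ is a Carleson function.
\end{theorem}

\subsubsection{The Riesz transform}

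For $\ve>0$ and $\xi\in\Sigma$ let
\[
\m R_\ve f(\xi)=\int_{d(\xi,y)>\ve}\nabla_\xi\Gamma(\xi,y)f(y)\,d\sigma(y).
\]

\begin{theorem}\label{thm.riesz}
Let $n\geq2$, and let $\Sigma$ be the boundary of a chord-arc domain in $\HH^n$, for instance an intrinsic Lipschitz graph. Then
\[
\Big\|\sup_{\ve>0}|\m R_\ve f|\Big\|_{L^q(\sigma)}\leq C(n,C_0,q)\,\|f\|_{L^q(\sigma)},\qquad 1<q<\infty.
\]
\end{theorem}

\begin{remark}
The restriction $n\geq2$ is necessary, by \cite{CLY2}.
\end{remark}

The kernel is not antisymmetric, and $\nabla u$ need not be harmonic when $u$ is. We therefore work with the adjoint, whose potentials are harmonic off $\Sigma$. When $n\geq2$, there are enough constant matrices $B$ with $\dv(B\nabla\,\cdot)=0$ on harmonic functions to prove a square function estimate for these potentials. The truncated adjoint then solves a Poisson problem with Carleson data, and Theorem \ref{thm.poisson} places it in BMO.

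\subsubsection{The converse, and the first Heisenberg group}

\begin{theorem}\label{thm.char}
Let $n\geq1$, and suppose that $\Omega^+$ and $\Omega^-=\HH^n\setminus\overline{\Omega^+}$ are chord-arc domains with common unbounded boundary $\Sigma$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma$ satisfies $(\mathrm{SGL}_2)$.
\item[(b)] $\Sigma$ satisfies $(\mathrm{SGL}_1)$.
\item[(c)] In each of $\Omega^+$ and $\Omega^-$, $(\Di_q)$ is solvable for some $q\in(1,\infty)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.h1}
There is a domain in $\HH^1$, bounded by an intrinsic Lipschitz graph, in which $(\Di_q)$ is solvable for no $q<\infty$. Its harmonic measure satisfies \eqref{eq.rh} for no $p>1$.
\end{corollary}

\begin{remark}
We do not determine the best exponent in Theorem \ref{thm.dir}; in particular we do not claim $(\Di_2)$. We also do not know whether solvability on one side suffices in Theorem \ref{thm.char}.
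\end{remark}

\subsection{Historical remarks}

\subsubsection{Harmonic measure}
Jerison \cite{Je1} studied the Dirichlet problem for $L$ in smooth domains and found that regularity is lost at characteristic points. Capogna and Garofalo \cite{CG} developed the potential theory of NTA domains. With Nhieu \cite{CGN}, they proved reverse H\"older inequalities for the Poisson kernel in smooth NTA domains with a uniform outer ball condition. For non-smooth boundaries, the closest result that we know is due to Orponen and Villa \cite{OV}. They solved the $L^2$ Dirichlet and Neumann problems in the flag domains of $\HH^1$, which are Lipschitz domains invariant under vertical translations. To our knowledge, general intrinsic Lipschitz graphs had not been treated in any dimension.

\subsubsection{The Riesz transform and the $\beta$ numbers}
The kernel $\nabla\Gamma$ governs removability for Lipschitz harmonic functions \cite{CM}. In $\HH^1$, boundedness was proved for compactly supported intrinsic $C^{1,\alpha}$ graphs in \cite{CFO}, and under a summability condition on the vertical oscillation in \cite{FO}. Chousionis, Li and Young proved the strong geometric lemma for intrinsic Lipschitz graphs when $n\geq2$ \cite{CLY1}. They also showed that both the lemma and the $L^2$ bound for the Riesz transform fail when $n=1$ \cite{CLY2}. As far as we know, the Riesz transform for $n\geq2$ had remained open. The geometric input of the present paper consists of these two works and the big pieces theorem of F\"assler, Orponen and Rigot \cite{FOR}.

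\subsubsection{Sources of the method}
Besides \cite{MPT}, we use several Euclidean ideas. Regularized distances with Carleson second derivatives appear in \cite{DFM,DEM}. The passage from Carleson estimates for bounded solutions to $A_\infty$ follows Kenig, Kirchheim, Pipher and Toro \cite{KKPT}. Testing a singular integral on the normal vector goes back to Semmes \cite{Se1}. Testing a square function on Poisson kernels is the method of Hofmann, Martell and Uriarte-Tuero \cite{HMU}, and the deduction of flatness from square function estimates is in the spirit of \cite{DS}.

\subsection{Related results}
The Poisson problem of \cite{MPT} has been developed further in the Euclidean setting in \cite{FL,BMP}; see \cite{To} for a survey of that theory. Our results for $\HH^1$ have a parabolic parallel. Caloric measure on a Lip$(1,1/2)$ graph can be singular \cite{KW}, and its $A_\infty$ property is equivalent to parabolic uniform rectifiability of the graph \cite{BHMN}; see also \cite{BHHW}.

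\subsection{Outline}
Section \ref{sec.prelim} collects background material. In Section \ref{sec.D} we construct the function $D$. Theorems \ref{thm.dir} and \ref{thm.poisson} are proved in Section \ref{sec.dir}, and Theorem \ref{thm.riesz} in Section \ref{sec.riesz}. Section \ref{sec.conv} contains the proofs of Theorem \ref{thm.char} and Corollary \ref{cor.h1}. Some auxiliary lemmas are proved in Appendix \ref{sec.app}.

\section{Preliminaries}\label{sec.prelim}

Throughout, $\Omega$ is a chord-arc domain. We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on the constants in the hypotheses. For $x\in\Omega$, $\hat x$ is a point of $\Sigma$ nearest to $x$, and $A(\xi,r)$ is the center of the interior ball in Definition \ref{def.cad}(b). If $\Omega$ is bounded then $\delta\leq\diam\Sigma$, and the conditions of Definition \ref{def.cad} extend to all $r\lesssim\diam\Sigma$.

\subsection{Geometric preliminaries}

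Any two points $x,y$ are joined by a horizontal curve of length $\lesssim d(x,y)$. Balls are convex in the Euclidean sense, and $|B(x,r)|=cr^Q$. By Definition \ref{def.cad}(a),
\begin{equation}\label{eq.layer}
|\{x\in B(\xi,r):\delta(x)<s\}|\lesssim s\,r^{Q-1},\qquad \xi\in\Sigma,\ 0<s\leq r.
\end{equation}

\subsubsection{Dyadic cubes}
We fix nested Borel partitions of $\Sigma$ into cubes $S$ with side lengths $\ell(S)=2^{-j}$ and centers $\xi_S$, such that $\Delta(\xi_S,c\ell(S))\subset S\subset\Delta(\xi_S,\ell(S))$ \cite{Ch,HK}. A cube is understood to carry its generation. For $K\geq1$ the regions
\[
W_S^K=\{x\in\Omega:\ \delta(x)\geq\ell(S)/K,\ \dist(x,S)\leq K\ell(S)\}
\]
have overlap bounded in terms of $K$. A family of numbers $a_S\geq0$ is \emph{Carleson} if $\sum_{S\subset S_0}a_S\sigma(S)\lesssim\sigma(S_0)$ for all cubes $S_0$. Thus $(\mathrm{SGL}_s)$ holds if and only if $\{\beta_s(\xi_S,4\ell(S))^2\}$ is Carleson.

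\begin{lemma}[see \cite{DS}]\label{lm.jn}
Suppose that each cube $S_0$ has a subset of measure at least $\kappa\sigma(S_0)$ whose points $\xi$ satisfy $\sum_{S:\,\xi\in S\subset S_0}a_S\leq N$. Then $\{a_S\}$ is Carleson, with constant $N/\kappa$.
\end{lemma}

\begin{proof}
The maximal cubes $S'\subset S_0$ with $\sum_{S'\subset S\subset S_0}a_S>N$ have total measure at most $(1-\kappa)\sigma(S_0)$. The cubes not contained in any $S'$ contribute at most $N\sigma(S_0)$. Now iterate in each $S'$.
\end{proof}

\subsubsection{Intrinsic Lipschitz graphs}
We use the following known results.
\begin{enumerate}
\item[(G1)] An intrinsic $\lambda$-Lipschitz graph is the graph of a continuous function and satisfies Definition \ref{def.cad}(a). Any set satisfying \eqref{eq.cone} is contained in an intrinsic $\lambda'$-Lipschitz graph, with $\lambda'=\lambda'(\lambda)$ \cite{FSS,FS,NY}.
\item[(G2)] If $n\geq2$, intrinsic $\lambda$-Lipschitz graphs satisfy $(\mathrm{SGL}_1)$ with a constant depending only on $n$ and $\lambda$ \cite{CLY1}.
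\item[(G3)] If $n=1$, there is $\lambda<1$ such that intrinsic $\lambda$-Lipschitz graphs do not satisfy $(\mathrm{SGL}_2)$ with a uniform constant \cite{CLY2}.
\item[(G4)] If $\Omega$ is chord-arc, there is $\lambda<1$ such that for each $\xi\in\Sigma$ and $r<\diam\Sigma$, some intrinsic $\lambda$-Lipschitz graph $\Lambda$ satisfies $\sigma(\Delta(\xi,r)\cap\Lambda)\gtrsim r^{Q-1}$ \cite{FOR}.
\end{enumerate}
Geometric lemmas are stable under big pieces \cite{DS,BHHLN}. This gives the next lemma, whose short proof is in Appendix \ref{sec.bp}.

\begin{lemma}\label{lm.sgl}
If $n\geq2$, the boundary of a chord-arc domain satisfies $(\mathrm{SGL}_1)$.
\end{lemma}

We also need a horizontal normal with non-degenerate averages. Call $\psi\geq0$ a \emph{bump at} $x\in\Omega$ if it is supported in $B(x,C\delta(x))$, has Lipschitz constant $\lesssim\delta(x)^{-Q}$, and satisfies $\int\psi\,d\sigma=1$.

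\begin{lemma}\label{lm.normal}
There is a bounded $\nu:\Sigma\to\R^{2n}$ such that
\begin{equation}\label{eq.gauss}
\int_{\HH^n\setminus\overline\Omega}\dv\Psi\,dy=\int_\Sigma\Psi\cdot\nu\,d\sigma,\qquad\Psi\in C^\infty_c(\HH^n;\R^{2n}).
\end{equation}
Moreover, there are bumps $\psi_x$ at $x$, depending measurably on $x\in\Omega$, with $|\int\psi_x\,\nu\,d\sigma|\gtrsim1$.
\end{lemma}

The proof is in Appendix \ref{sec.normal}.

\subsubsection{Carleson functionals and square functions}
We use the following form of the duality between $\m N$ and $\Car$; compare \cite{HR,MPT}.

\begin{lemma}\label{lm.dual}
For Borel functions $F,F'$ on $\Omega$ we have $\int_\Omega|FF'|\,dx\lesssim\int_\Sigma\m NF\;\Car F'\,d\sigma$.
\end{lemma}

\begin{proof}
We may assume that $F$ has bounded support. If $|F(x)|>s$, then $\m NF>s$ on $\Delta(\hat x,\delta(x))$. By Vitali's lemma there are such points $x_i$ for which the balls $\Delta_i=\Delta(\hat x_i,\delta(x_i))$ are disjoint and the balls $B(\hat x_i,6\delta(x_i))$ cover $\{|F|>s\}$. Hence
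\[
\int_{\{|F|>s\}}|F'|\,dx\lesssim\sum_i\sigma(\Delta_i)\inf_{\Delta_i}\Car F'\leq\int_{\{\m NF>s\}}\Car F'\,d\sigma.
\]
Integrate in $s$.
\end{proof}

Put $\kappa_x(y)=\delta(x)\,d(x,y)^{-Q}$. A (matrix-valued) kernel $\theta$ on $\Omega\times\Sigma$ is \emph{admissible} if
\begin{equation}\label{eq.adm}
|\theta(x,y)|\lesssim\kappa_x(y),\qquad|\theta(x,y)-\theta(x,y')|\lesssim\frac{d(y,y')}{\delta(x)}\big(\kappa_x(y)+\kappa_x(y')\big).
\end{equation}
By homogeneity and left invariance, $|\nabla_x^i\nabla_y^j\Gamma(x,y)|\lesssim d(x,y)^{2-Q-i-j}$. Therefore $\delta(x)\nabla_x\nabla_y\Gamma$ and $\delta(x)\nabla_x^2\Gamma$ are admissible, and so is any family of bumps $\psi_x(y)$. Given $\theta$ and bumps $\psi_x$, set
\begin{equation}\label{eq.theta}
\Theta f(x)=\int\theta(x,y)f(y)\,d\sigma(y),\quad \mathsf m(x)=\int\theta(x,y)\,d\sigma(y),\quad\wt\Theta f(x)=\Theta f(x)-\mathsf m(x)\int\psi_xf\,d\sigma.
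\end{equation}

\begin{lemma}\label{lm.sq}
Let $\theta$ be admissible.
\begin{enumerate}
\item[(i)] If $|f|\leq1$, then $\Car(|\wt\Theta f|^2/\delta)\lesssim1$.
\item[(ii)] For fixed $K$, the operator $\m Af(\xi)=\big(\sum_{S\ni\xi}\ell(S)^{-Q}\int_{W^K_S}|\wt\Theta f|^2\,dx\big)^{1/2}$ is of weak type $(1,1)$.
\end{enumerate}
\end{lemma}

This is standard (see \cite{HMMM}); a proof is given in Appendix \ref{sec.sq}.

\subsection{Subelliptic PDE preliminaries}

Harmonic functions are smooth and obey the maximum principle and Harnack's inequality \cite{Bo}. If $u$ is harmonic in $B(x,r)$, then
\begin{equation}\label{eq.int}
|\nabla u(x)|\lesssim\frac1r\sup_{B(x,r)}|u|,\qquad|\nabla^ju(x)|^2\lesssim\fint_{B(x,r)}|\nabla^ju|^2\,dy,\quad j=1,2.
\end{equation}
The first estimate follows from hypoellipticity and scaling. For the second, subtract an affine function and use in addition the Poincar\'e inequality \cite{Je2}.

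There are $\eta_0>0$ and $K_0\geq2$ with the following properties.
\begin{enumerate}
\item[(P1)] If $u$ is harmonic in $\Omega\cap B(\xi,r)$ and vanishes continuously on $\Delta(\xi,r)$, then $|u(x)|\lesssim(d(x,\xi)/r)^{\eta_0}\sup|u|$ in $\Omega\cap B(\xi,r)$.
\item[(P2)] If $u\geq0$ is harmonic in $\Omega\cap B(\xi,K_0r)$ and vanishes continuously on $\Delta(\xi,K_0r)$, then $u\lesssim u(A(\xi,r))$ in $\Omega\cap B(\xi,2r)$.
\end{enumerate}
See \cite{CG}. Both statements are local, so the boundedness of $\Omega$ assumed there plays no role; see also \cite{KM}. By (P1), $\omega^x$ is a probability measure, and a bounded harmonic function that is continuous on $\overline\Omega$ is the $\omega^x$-integral of its boundary values. The Green function is symmetric, $0\leq G\leq\Gamma$, and
\begin{equation}\label{eq.rep}
\int_\Sigma\phi\,d\omega^x-\phi(x)=\int_\Omega G(x,y)L\phi(y)\,dy,\qquad\phi\in C_c^\infty(\HH^n).
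\end{equation}
By a cut-off, \eqref{eq.rep} extends to smooth $\phi$ such that $|\nabla^j(\phi-c)|=O(\|y\|^{-1-j})$ at infinity for $j\leq2$ and some constant $c$.

Harnack's inequality and the maximum principle in $\Omega\setminus\overline B(y,\delta(y)/2)$ give, for every Borel set $E\subset\Sigma$,
\begin{equation}\label{eq.pole}
\omega^x(E)\gtrsim\delta(y)^{Q-2}G(x,y)\,\omega^y(E),\qquad x\in\Omega\setminus B(y,\delta(y)/2).
\end{equation}
By (P1) and Harnack's inequality, $\omega^y(\Delta(\xi,r))\gtrsim1$ when $d(y,\xi)\lesssim r\approx\delta(y)$. Together with \eqref{eq.pole}, this gives the lower bound in
\begin{equation}\label{eq.cfms}
\omega^x(\Delta(\xi,r))\approx r^{Q-2}G(x,A(\xi,r)),\qquad d(x,\xi)\geq K_0r.
\end{equation}
The upper bound follows from \eqref{eq.rep} and (P2). After enlarging $K_0$, Harnack's inequality shows that $\omega^x(S)\approx\ell(S)^{Q-2}G(x,A(\xi_S,\ell(S)))$ when $\dist(x,S)\geq K_0\ell(S)$. It also shows that $\omega^x$ is doubling on the subcubes of such a cube $S$.

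\section{The almost harmonic distance}\label{sec.D}

In this section $n\geq1$ and $\Sigma$ satisfies $(\mathrm{SGL}_1)$.

\begin{proposition}\label{prop.D}
There are $D,H\in C^\infty(\Omega)$, $V\in C^\infty(\Omega;\R^{2n})$ and a bounded function $\alpha\geq0$ such that $D\approx\delta$, $|\nabla D|\lesssim1$, $\Car(\alpha^2/\delta)\lesssim1$, and
\begin{equation}\label{eq.D}
LD=H+\dv V,\qquad|V|\lesssim\alpha,\qquad|H|\lesssim\alpha^2/\delta.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop.D}}

\subsubsection{Step 1: Comparison of approximating planes}
Let $P,P'$ be normalized affine functions with $\fint_{\Delta(\xi,r)}(|P|+|P'|)\,d\sigma\leq\beta r$, where $\beta$ is small. We claim that, after replacing $P'$ by $-P'$ if necessary,
\begin{equation}\label{eq.planes}
r|\nabla P-\nabla P'|+|P-P'|\lesssim\beta r\qquad\text{in }B(\xi,3r).
\end{equation}
Choose the sign so that $\nabla P\cdot\nabla P'\geq0$. If the gradients differ, write $P'=\sqrt{1-s^2}\,P+sP''$, with $s>0$, $P''$ normalized and $\nabla P''\perp\nabla P$. The $\ve r$-neighborhood of
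\[
Z=\{x\in B(\xi,r):|P(x)|\leq\ve r,\ |P''(x)|\leq\ve r\}
\]
has volume $\lesssim\ve^2r^Q$. So $Z$ is covered by $\lesssim\ve^{2-Q}$ balls of radius $\ve r$, and $\sigma(Z)\lesssim\ve r^{Q-1}$. Fixing $\ve$ small, we get $\fint_{\Delta(\xi,r)}(|P|+|P''|)\,d\sigma\gtrsim r$. Since $\beta$ is small, $\fint|P''|\,d\sigma\gtrsim r$, while $s\fint|P''|\,d\sigma\leq\beta r$. Thus $s\lesssim\beta$, which bounds the difference of the gradients. Finally, $|P-P'|\leq\beta r$ at some point of $\Delta(\xi,r)$, and \eqref{eq.planes} follows.

\subsubsection{Step 2: Definition of $D$}
Cover $\Omega$ by balls $B_i=B(x_i,r_i/100)$, where $r_i=\delta(x_i)$, so that the $2B_i$ have bounded overlap. Let $\varphi_i\in C_c^\infty(2B_i)$ be a partition of unity with $|\nabla^j\varphi_i|\lesssim r_i^{-j}$. Put $\beta_i=\beta_1(\hat x_i,20r_i)$, and let $P_i$ attain the infimum. By $(\mathrm{SGL}_1)$,
\begin{equation}\label{eq.pack}
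\sum_{i:\,2B_i\cap B(\xi,r)\neq\varnothing}\beta_i^2\,r_i^{Q-1}\lesssim r^{Q-1}.
\end{equation}
Call $i$ \emph{good} if $\beta_i\leq\beta_*$, for a small constant $\beta_*$.

Let $i$ be good. By Definition \ref{def.cad}(a) we have $|P_i|\leq\ve r_i$ on $\Delta(\hat x_i,10r_i)$, with $\ve\approx\beta_*^{1/Q}$. The convex sets $Y^\pm=\{x\in B(\hat x_i,10r_i):\pm P_i(x)>\ve r_i\}$ therefore miss $\Sigma$. If $\ve$ is small, each of the two balls in Definition \ref{def.cad}(b), taken in $B(\hat x_i,r_i)$, meets $Y^+\cup Y^-$. Hence, after a change of sign, $Y^+\subset\Omega$ and $Y^-\cap\Omega=\varnothing$. The ball $B(x_i,r_i)$ then misses $Y^-$, and moving from $x_i$ in the direction $-\nabla P_i$ shows that $P_i(x_i)\geq(1-\ve)r_i$. Also $P_i(x_i)\leq(1+\ve)r_i$. So $r_i/2\leq P_i\leq2r_i$ on $2B_i$.

Set $D_i=P_i$ if $i$ is good, $D_i=r_i$ otherwise, and $D=\sum_i\varphi_iD_i$. Then $D\approx\delta$ and $|\nabla D|+\delta|\nabla^2D|\lesssim1$. Define
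\[
e=|\nabla D|^2-1,\qquad\alpha=|e|+\delta|\nabla^2D|.
\]
Write $j\sim i$ if $2B_j$ meets $B_i$. We claim that
\begin{equation}\label{eq.alpha}
\alpha\lesssim\sum_{j\sim i}\beta_j\qquad\text{on }B_i.
\end{equation}
This is clear if some $j\sim i$ is not good. Otherwise apply Step 1 to $P_i$ and $P_j$ in $\Delta(\hat x_i,r_i)$. No change of sign occurs, because both functions are $\gtrsim r_i$ at a common point. On $B_i$ we have $D-P_i=\sum_{j\sim i}\varphi_j(P_j-P_i)$, while $|\nabla P_i|=1$ and $\nabla^2P_i=0$. So \eqref{eq.planes} gives \eqref{eq.alpha}. By \eqref{eq.pack}, $\alpha^2/\delta$ is a Carleson function.

\subsubsection{Step 3: The Poisson equation}
From \eqref{eq.comm} we get $X_kL=LX_k+2\sum_jJ_{jk}X_jT$ and $\dv(J\nabla D)=-nTD$. The first identity gives the Bochner formula
\begin{equation}\label{eq.boch}
\nabla D\cdot\nabla LD=\tfrac12Le-|\nabla^2D|^2+2J\nabla D\cdot\nabla TD.
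\end{equation}
Since $J\nabla D\cdot\nabla D=0$, we also have
\begin{align*}
\dv(D\,LD\,\nabla D)&=(1+e)LD+D(LD)^2+D\,\nabla D\cdot\nabla LD,\\
D\,Le&=\dv(D\nabla e-e\nabla D)+e\,LD,\\
D\,J\nabla D\cdot\nabla TD&=\dv(D\,TD\,J\nabla D)+nD(TD)^2.
\end{align*}
Insert \eqref{eq.boch} in the first line and use the other two. The result is $LD=H+\dv V$, with
\begin{align*}
V&=D\,LD\,\nabla D-\tfrac12D\nabla e+\tfrac12e\nabla D-2D\,TD\,J\nabla D,\\
H&=-\tfrac32e\,LD-D(LD)^2+D|\nabla^2D|^2-2nD(TD)^2.
\end{align*}
As $|LD|+|TD|+|\nabla e|\lesssim|\nabla^2D|\leq\alpha/\delta$, we obtain \eqref{eq.D}.\hfill$\square$

\subsection{Bounded harmonic functions}

\begin{corollary}\label{cor.cme}
If $u$ is harmonic in $\Omega$ and $|u|\leq1$, then $\Car(\delta|\nabla u|^2)\lesssim1$.
\end{corollary}

\begin{proof}
By \eqref{eq.int}, the field $Y=D\nabla(u^2)-u^2(\nabla D-V)$ is bounded, and by \eqref{eq.D},
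\[
\dv Y=2D|\nabla u|^2+V\cdot\nabla(u^2)-Hu^2\geq c\,\delta|\nabla u|^2-C\alpha^2/\delta.
\]
Let $0\leq\phi\leq1$ be a cut-off that equals $1$ on $B(\xi,r)$, vanishes off $B(\xi,2r)$ and has $|\nabla\phi|\lesssim1/r$. For $s<r$ let $\phi_s=\phi\min\{1,(\delta/s-1)_+\}$ in $\Omega$. By \eqref{eq.layer}, $\int|\nabla\phi_s|\,dx\lesssim r^{Q-1}$. Integrating against $\phi_s$ gives $\int\phi_s\,\delta|\nabla u|^2\,dx\lesssim r^{Q-1}$. Let $s\to0$.
\end{proof}

\section{The Dirichlet and Poisson problems}\label{sec.dir}

We now assume the hypotheses of Theorem \ref{thm.dir}. By Lemma \ref{lm.sgl}, Corollary \ref{cor.cme} applies.

\subsection{Proof of Theorem \ref{thm.dir}}
The main step adapts the argument of \cite{KKPT}.

\begin{lemma}\label{lm.ainf}
For each $\tau>0$ there is $\tau'>0$ with the following property. If $S_0$ is a cube, $\dist(x,S_0)\geq K_0\ell(S_0)$, and $E\subset S_0$ is a Borel set with $\omega^x(E)\leq\tau'\omega^x(S_0)$, then $\sigma(E)\leq\tau\sigma(S_0)$.
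\end{lemma}

\begin{proof}
Write $\omega=\omega^x$. The constants $\eta$ and $\ve$ will be small, and the integer $N$ large. Put $\tau'=\ve^N/2$, and take an open set $O\supset E$ with $\omega(O)\leq\ve^N\omega(S_0)$. For $1\leq l\leq N$, let $\m F_l$ be the family of maximal cubes $S\subset S_0$ with $\omega(O\cap S)>\ve^{N+1-l}\omega(S)$, and let $O_l$ be their union. Then $E\subset O_N\subset\dots\subset O_1$. Since $S_0\notin\m F_l$, doubling gives $\omega(O\cap S)\lesssim\ve^{N+1-l}\omega(S)$ for $S\in\m F_l$. Hence
\begin{equation}\label{eq.cover}
\omega(O_{l+1}\cap S)\leq\ve^{l-N}\omega(O\cap S)\lesssim\ve\,\omega(S),\qquad S\in\m F_l,\ l<N.
\end{equation}
In particular no cube belongs to two of the families, if $\ve$ is small.

For $S\in\m F_l$ with $l<N$, define
\[
S^+=\Delta(\xi_S,\eta^2\ell(S)),\qquad y_S^-=A(\xi_S,\eta\ell(S)),\qquad y_S^+=A(\xi_S,\eta^3\ell(S)).
\]
By (P1), \eqref{eq.cfms} and $G\leq\Gamma$,
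\[
\omega^{y_S^+}(\Sigma\setminus S^+)+\omega^{y_S^-}(\Sigma\setminus S)\lesssim\eta^{\eta_0},\qquad\omega^{y_S^-}(S^+)\lesssim\eta^{Q-2}.
\]
Fix $\eta$ so that $S^+\subset S$ and these three quantities are at most $1/16$. By Harnack's inequality, \eqref{eq.pole} with $y=A(\xi_S,\ell(S))$, and \eqref{eq.cover},
\[
\omega^{y_S^\pm}(O_{l+1}\cap S)\lesssim_\eta\frac{\omega(O_{l+1}\cap S)}{\omega(S)}\lesssim\ve.
\]
Fix $\ve$ so that the left side is at most $1/16$.

Let $F=\bigcup_{l<N}\bigcup_{S\in\m F_l}(S^+\setminus O_{l+1})$ and $u(y)=\omega^y(F)$. For $S\in\m F_l$ we have $F\cap(S\setminus O_{l+1})=S^+\setminus O_{l+1}$. Therefore $u(y_S^+)\geq7/8$ and $u(y_S^-)\leq3/16$. The points $y_S^\pm$ are joined by a horizontal curve of length $\lesssim\ell(S)$ on which $\delta\gtrsim_\eta\ell(S)$. So \eqref{eq.int} gives
\[
\sigma(S)\lesssim\int_{W_S^K}\delta|\nabla u|^2\,dy,\qquad K=K(\eta).
\]
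Summing over $S$ and using Corollary \ref{cor.cme}, we get $(N-1)\sigma(E)\leq\sum_{l<N}\sigma(O_l)\lesssim\sigma(S_0)$. It remains to choose $N$ large.
\end{proof}

The lemma shows that $\sigma\ll\omega^x$. Apply it with $\tau=1/2$ to the complement of a set $F$ in a subcube $S$ of $S_0$:
\[
\sigma(F)<\tfrac12\sigma(S)\quad\Longrightarrow\quad\omega^x(F)<(1-\tau')\omega^x(S),\qquad F\subset S\subset S_0.
\]
By martingale convergence, $\omega^x\ll\sigma$ on $S_0$. The Calder\'on--Zygmund argument of \cite{CF} then gives a reverse H\"older inequality on $S_0$, with uniform $p>1$. A ball $\Delta(\xi,r)$ is covered by boundedly many cubes of comparable size. By \eqref{eq.cfms} their harmonic measures are comparable to that of the ball. This proves \eqref{eq.rh}.

For $x\in\Omega$ and $R\geq\delta(x)/2$, let $\Sigma_R=\{\zeta\in\Sigma:R/2\leq d(x,\zeta)\leq3R\}$. Cover $\Sigma_R$ by boundedly many balls of radius $cR$, with $c$ so small that \eqref{eq.rh} applies to each. By (P1), each has harmonic measure $\lesssim(\delta(x)/R)^{\eta_0}$. Hence
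\begin{equation}\label{eq.ann}
\|k^x\|_{L^p(\Sigma_R)}\lesssim\Big(\frac{\delta(x)}R\Big)^{\eta_0}R^{-(Q-1)/p'}.
\end{equation}
Summing over $R=2^{j-1}\delta(x)$, $j\geq0$, we find that $\int|f|\,d\omega^x\lesssim\m M(|f|^{p'})(\xi)^{1/p'}$ for $x\in\gamma(\xi)$. This proves $(\Di_q)$ for $q>p'$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm.poisson}}
Since $G\leq\Gamma$, the ball $B(x,\delta(x)/2)$ contributes at most a multiple of the first term. Write $\mu=\m M(\Car(\delta H)^{p'})(\xi)^{1/p'}$. For $R=2^{j-1}\delta(x)$, $j\geq0$, split $\{y\in\Omega:R\leq d(x,y)<2R\}$ into the part $\Omega'_R$ where $\delta(y)>R/4$ and the remainder $\Omega''_R$.

On $\Omega'_R$, (P1) gives $G(x,y)\lesssim2^{-j\eta_0}R^{2-Q}$. Thus
\[
\int_{\Omega'_R}G(x,y)|H|\,dy\lesssim2^{-j\eta_0}R^{1-Q}\int_{B(\xi,6R)\cap\Omega}\delta|H|\,dy\lesssim2^{-j\eta_0}\inf_{\Delta(\xi,R)}\Car(\delta H)\lesssim2^{-j\eta_0}\mu.
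\]
For $y\in\Omega''_R$, \eqref{eq.pole} gives $G(x,y)/\delta(y)\lesssim\delta(y)^{1-Q}\omega^x(\Delta(\hat y,\delta(y)))$. Therefore
\[
\m N\big(\one_{\Omega''_R}\,G(x,\cdot)/\delta\big)\lesssim\one_{\Sigma_R}\,\m M(k^x\one_{\Sigma_R}).
\]
By Lemma \ref{lm.dual}, H\"older's inequality and \eqref{eq.ann},
\[
\int_{\Omega''_R}G(x,y)|H|\,dy\lesssim\|k^x\|_{L^p(\Sigma_R)}\,\|\Car(\delta H)\|_{L^{p'}(\Sigma_R)}\lesssim2^{-j\eta_0}\mu.
\]
Now sum in $j$.\hfill$\square$

\section{Proof of Theorem \ref{thm.riesz}}\label{sec.riesz}

Let $n\geq2$. For bounded $f:\Sigma\to\R^{2n}$ with compact support, consider the harmonic function
\[
U(x)=\int_\Sigma\nabla_y\Gamma(x,y)\cdot f(y)\,d\sigma(y),\qquad x\in\Omega.
\]
Then $\delta\nabla U=\Theta f$, where $\Theta$ has the admissible kernel $\delta(x)\nabla_x\nabla_y\Gamma(x,y)$. We use the notation \eqref{eq.theta}, with the bumps of Lemma \ref{lm.normal}.

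\subsection{Step 1: A family of test functions}
Let $\m B$ be the space of matrices $B=bI+B'$, where $b\in\R$, $B'$ is antisymmetric and $\sum_{j,k}B'_{jk}J_{jk}=0$. By \eqref{eq.comm}, $\dv(B^T\nabla\phi)=bL\phi$ for every smooth $\phi$.

Fix $x\in\Omega$, and let $\phi(y)$ be a component of $\nabla_x\Gamma(x,y)$. It is harmonic for $y\neq x$. Apply \eqref{eq.gauss} to $B^T\nabla\phi$, multiplied by a cut-off that vanishes near $x$ and outside $B(x,2R)$ and equals $1$ on $B(x,R)\setminus\Omega$. Since $|\nabla\phi|\lesssim d(x,y)^{-Q}$, the error due to the cut-off is $O(1/R)$. Letting $R\to\infty$, we obtain
\begin{equation}\label{eq.test}
\Theta(B\nu)=0\quad\text{in }\Omega,\qquad B\in\m B.
\end{equation}

We claim that for each unit vector $a$ and each $v\in\R^{2n}$ there is $B\in\m B$ with
\begin{equation}\label{eq.span}
Ba=v,\qquad|B|\lesssim|v|.
\end{equation}
As $n\geq2$, there is a unit vector $w$ orthogonal to $a$ and $Ja$. Then $Jw$ is orthogonal to $a$ too. With $v'=v-(v\cdot a)a$, take
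\[
B=(v\cdot a)I+\big(v'a^T-a\,v'^T\big)-(v'\cdot Ja)\big((Jw)w^T-w(Jw)^T\big).
\]
The two antisymmetric matrices in parentheses have inner products $2v'\cdot Ja$ and $2$ with $J$, so $B\in\m B$. The first maps $a$ to $v'$ and the second maps $a$ to $0$, so $Ba=v$.

\subsection{Step 2: The square function}
Let $a(x)=\int\psi_x\nu\,d\sigma$, so that $|a(x)|\gtrsim1$. By \eqref{eq.test}, $\wt\Theta(B\nu)(x)=-\mathsf m(x)Ba(x)$. If $\{B_i\}$ is a fixed basis of $\m B$, then \eqref{eq.span} gives
\[
|\mathsf m(x)|\lesssim\sum_i|\mathsf m(x)B_ia(x)|=\sum_i|\wt\Theta(B_i\nu)(x)|.
\]
By Lemma \ref{lm.sq}(i), $|\mathsf m|^2/\delta$ is a Carleson function. From now on let $|f|\leq1$. Then $|\Theta f|\leq|\wt\Theta f|+|\mathsf m|$, and so
\begin{equation}\label{eq.U}
\Car(\delta|\nabla U|^2)\lesssim1.
\end{equation}

\subsection{Step 3: A Poisson problem for the truncations}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. Put
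\[
U_\ve(x)=\int_\Sigma\chi\Big(\frac{d(x,y)}\ve\Big)\nabla_y\Gamma(x,y)\cdot f(y)\,d\sigma(y),\qquad x\in\HH^n.
\]
This function is smooth and bounded, and $|\nabla^jU_\ve|=O(\|x\|^{1-Q-j})$ at infinity. In $\Omega$ it equals $U$ where $\delta>\ve$, and
\[
|\nabla U_\ve|\lesssim(\delta+\ve)^{-1},\qquad|LU_\ve|\lesssim\ve^{-2}\one_{\{\delta\leq\ve\}}.
\]
Let $H_\ve=|\nabla U_\ve|^2+|LU_\ve|$. By \eqref{eq.U} and \eqref{eq.layer}, we have $\delta^2H_\ve\lesssim1$ and $\Car(\delta H_\ve)\lesssim1$, uniformly in $\ve$.

Fix $x\in\Omega$, and let $\phi=\big(1+(U_\ve-U_\ve(x))^2\big)^{1/2}$. The function $s\mapsto(1+s^2)^{1/2}$ has first and second derivatives bounded by $1$, so $|L\phi|\leq H_\ve$. By \eqref{eq.rep} and Theorem \ref{thm.poisson},
\begin{equation}\label{eq.garsia}
\int_\Sigma|U_\ve-U_\ve(x)|\,d\omega^x\leq1+\int_\Omega G(x,y)H_\ve(y)\,dy\lesssim1.
\end{equation}

\subsection{Step 4: Conclusion}
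Let $\Delta=\Delta(\xi,r)$, $x=A(\xi,r)$ and $c_\Delta=U_\ve(x)$. Cover $\Delta$ by boundedly many cubes $S$ with $\ell(S)\approx r$ and $\dist(x,S)\geq K_0\ell(S)$. Each has $\omega^x(S)\gtrsim1$. By \eqref{eq.garsia} and Lemma \ref{lm.ainf}, for each $\tau\in(0,1/2)$ there is $N(\tau)$ such that
\[
E=\{\zeta\in\Delta:|U_\ve(\zeta)-c_\Delta|>N(\tau)\}\quad\text{satisfies}\quad\sigma(E)\leq\tau\sigma(\Delta).
\]
Let $b=\|U_\ve\|_{\mathrm{BMO}(\sigma)}$, which is finite. Since $\sigma(E)\leq\sigma(\Delta)/2$, the mean of $U_\ve$ on $\Delta$ is within $N(\tau)+2b$ of $c_\Delta$. By the John--Nirenberg inequality,
\[
\fint_\Delta|U_\ve-c_\Delta|\,d\sigma\leq2N(\tau)+C\tau^{1/2}b.
\]
Take the supremum over $\Delta$ and choose $\tau$ small. This gives $b\lesssim1$, and then $\fint_\Delta|U_\ve-c_\Delta|\,d\sigma\lesssim1$. If $f$ is supported in $\Delta$, then also $|c_\Delta|\lesssim1$.

Let $\wt{\m R}_\ve$ be the operator on $\Sigma$ with kernel $\chi(d(x,y)/\ve)\nabla_x\Gamma(x,y)$. This is a standard kernel, uniformly in $\ve$. By the symmetry of $\Gamma$, $U_\ve|_\Sigma=\wt{\m R}_\ve^*f$. We have therefore proved that
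\begin{equation}\label{eq.T1}
\Big|\int_\Sigma\wt{\m R}_\ve g\cdot f\,d\sigma\Big|\lesssim\|f\|_\infty\|g\|_\infty\,\sigma(\Delta)
\end{equation}
whenever $f$ and $g$ are supported in the same ball $\Delta$. For each component of $\wt{\m R}_\ve$, \eqref{eq.T1} gives the weak boundedness property. It also shows that this component and its adjoint map $1$ into BMO: use \eqref{eq.T1} on $2\Delta$, and the regularity of the kernel off $2\Delta$. By the $T(1)$ theorem on spaces of homogeneous type \cite{DJS,Ch}, the operators $\wt{\m R}_\ve$ are uniformly bounded in $L^2(\sigma)$. Since $|\m R_\ve g-\wt{\m R}_\ve g|\lesssim\m Mg$, the theorem follows from Calder\'on--Zygmund theory and Cotlar's inequality.\hfill$\square$

\section{The converse}\label{sec.conv}

\subsection{Proof of Theorem \ref{thm.char}}
The implication (a)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(c) is contained in Theorem \ref{thm.dir}. Assume (c). Fix $x_0\notin\Sigma$, write $z(x)$ for the $z$-coordinate of $x$, and define
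\[
F(x)=\int_\Sigma\Big[\Gamma(x,y)-\Gamma(x_0,y)-\nabla_{x_0}\Gamma(x_0,y)\cdot\big(z(x)-z(x_0)\big)\Big]\,d\sigma(y).
\]
For $x$ in a bounded set, the integrand is $O(\|y\|^{-Q})$ at infinity. So $F$ is continuous on $\HH^n$ and $-LF=\sigma$. For a cube $S$, let $W_S^{K,\pm}$ be the regions $W_S^K$ of $\Omega^\pm$, and put
\[
g_S=\sup\big\{\delta(x)|\nabla^2F(x)|:x\in W_S^{K,+}\cup W_S^{K,-}\big\}.
\]

\subsubsection{Step 1: The family $\{g_S^2\}$ is Carleson for each $K$}
We work in $\Omega^+$, using $(\Di_q)$ in $\Omega^-$; the other side is symmetric. Let $\Theta$ have the admissible kernel $\delta(x)\nabla_x^2\Gamma(x,y)$, so that $\mathsf m=\delta\nabla^2F$. Take $\psi_x(y)=c_x\big(C_K-d(x,y)/\delta(x)\big)_+$, with $c_x$ a normalizing factor and $C_K$ so large that $\psi_x\gtrsim\one_S/\sigma(S)$ whenever $x\in W_S^{K,+}$. By \eqref{eq.int}, and since $K$ is arbitrary, it suffices to show that the numbers
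\[
a_S=\ell(S)^{-Q}\int_{W_S^{K,+}}|\mathsf m|^2\,dx
\]
form a Carleson family.

Fix a cube $S_0$. By (P1) there is $y_0\in\Omega^-$ with $\delta(y_0)\approx\ell(S_0)$ whose harmonic measure $\omega_-^{y_0}$ in $\Omega^-$ satisfies $\omega_-^{y_0}(S_0)\geq1/2$. For $f\in C_c(\Sigma)$, the non-tangential maximal function of the solution is at least $|\int f\,d\omega_-^{y_0}|$ on $\Delta(\hat y_0,\delta(y_0))$. So $(\Di_q)$ and duality give $\sigma(S_0)\,\omega_-^{y_0}=b\,\sigma$, where
\[
b\geq0,\qquad\|b\|_{L^1}=\sigma(S_0),\qquad\|b\|_{L^{q'}}\lesssim\sigma(S_0)^{1/q'},\qquad\int_{S_0}b\,d\sigma\geq\tfrac12\sigma(S_0).
\]
For $x\in\Omega^+$, the function $\Gamma(x,\cdot)$ is bounded and harmonic in $\Omega^-$. Hence $\int\Gamma(x,y)b(y)\,d\sigma(y)=\sigma(S_0)\Gamma(x,y_0)$. As $d(x,y_0)\gtrsim\ell(S_0)$, we get
\[
|\Theta b(x)|\lesssim\delta(x)/\ell(S_0).
\]

Remove from $S_0$ the maximal subcubes on which the mean of $b$ is less than $1/4$. The integral of $b$ over the remaining set is at least $\sigma(S_0)/4$. By H\"older's inequality, that set has measure $\gtrsim\sigma(S_0)$. By Lemma \ref{lm.sq}(ii), it has a subset $E$ with $\sigma(E)\gtrsim\sigma(S_0)$ on which $\m Ab\lesssim1$. If $\xi\in E$, $\xi\in S\subset S_0$ and $x\in W_S^{K,+}$, then $\int\psi_xb\,d\sigma\gtrsim1$. Therefore
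\[
|\mathsf m(x)|\lesssim|\Theta b(x)|+|\wt\Theta b(x)|\lesssim\ell(S)/\ell(S_0)+|\wt\Theta b(x)|.
\]
Hence $\sum_{S:\,\xi\in S\subset S_0}a_S\lesssim1+\m Ab(\xi)^2\lesssim1$ on $E$, and Lemma \ref{lm.jn} applies.

\subsubsection{Step 2: Affine approximation of $F$ on each side}
Fix a cube $S$, and let $r=\ell(S)$, $B=B(\xi_S,4r)$ and $\Delta=B\cap\Sigma$. Set
\[
h_S^2=\sum_{S'}\frac{\ell(S')}{\ell(S)}\,\frac{\sigma(S')}{\sigma(S)}\,g_{S'}^2,
\]
where the sum is over the cubes $S'$ that meet $2B$ and have $\ell(S')\leq r$. By Step 1 and a change in the order of summation, $\{h_S^2\}$ is Carleson.

Let $A^\pm(\xi,s)$ denote the points $A(\xi,s)$ of $\Omega^\pm$. Let $P^\pm$ be the affine function with the same value and gradient as $F$ at $A^\pm(\xi_S,r)$. For $\zeta\in2B\cap\Sigma$, let $S_i(\zeta)$ be the cube of side $2^{-i}r$ containing $\zeta$. By Definition \ref{def.cad}(c), we can join $A^\pm(\xi_S,r)$ to $\zeta$ through the points $A^\pm(\zeta,2^{-i}r)$, $i\geq0$. If $K$ is large, the $i$-th arc has length $\lesssim2^{-i}r$ and lies in $W^{K,\pm}_{S_i(\zeta)}$. On that arc, $|\nabla F-\nabla P^\pm|\lesssim\sum_{j\leq i}g_{S_j(\zeta)}$. Integrating once more,
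\[
|F(\zeta)-P^\pm(\zeta)|\lesssim r\sum_{i\geq0}2^{-i}g_{S_i(\zeta)}.
\]
For $x\in B\cap\Omega^\pm$ we take $\zeta=\hat x$, stop the chain when $2^{-i}r\approx\delta(x)$, and add a last arc ending at $x$. This gives the same bound for $|F(x)-P^\pm(x)|$, with the sum restricted to $2^{-i}r\gtrsim\delta(x)$. The points $x$ with $\hat x\in S'$ and $\delta(x)\lesssim\ell(S')$ have volume $\lesssim\ell(S')^Q$. So the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq.affine}
\Big(\fint_\Delta|F-P^\pm|^2\,d\sigma\Big)^{1/2}+r^{-Q}\int_{B\cap\Omega^\pm}|F-P^\pm|\,dx\lesssim r\,h_S.
\end{equation}

\subsubsection{Step 3: The gradient of $F$ jumps}
Let $P=P^+-P^-$ and $s=|\nabla P|$. By \eqref{eq.affine},
\begin{equation}\label{eq.P}
\Big(\fint_\Delta|P|^2\,d\sigma\Big)^{1/2}\lesssim r\,h_S,
\end{equation}
and hence $|P|\lesssim r(h_S+s)$ on $B$. Take $\phi\in C_c^\infty(B)$ with $\phi\geq0$, $\phi=1$ on $\frac12B$ and $|L\phi|\lesssim r^{-2}$. Since $-L(F-P^+)=\sigma$,
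\[
r^{Q-1}\lesssim\int\phi\,d\sigma\lesssim r^{-2}\int_B|F-P^+|\,dx\lesssim r^{Q-1}(h_S+s).
\]
So either $h_S\gtrsim1$ or $s\gtrsim1$. In the first case $\beta_2(\xi_S,4r)\lesssim1\lesssim h_S$. In the second, \eqref{eq.P} applied to the normalized function $P/s$ gives $\beta_2(\xi_S,4r)\lesssim h_S$. Since $\{h_S^2\}$ is Carleson, $(\mathrm{SGL}_2)$ holds.\hfill$\square$

\subsection{Proof of Corollary \ref{cor.h1}}
By (G3), after translations, dilations and rotations, there are intrinsic $\lambda$-Lipschitz graphs $\Lambda_j\ni0$ in $\HH^1$ with a common direction $a$, for which the left side of \eqref{eq.sgl}, with $s=2$, $\xi=0$ and $R=1$, tends to infinity. Let $v=(4+4/\lambda)Ja$, and consider
\[
\bigcup_{j\geq1}\,(jv,0)\cdot\big(\Lambda_j\cap B(0,2)\big).
\]
Two points in different pieces are at distance at least $4/\lambda$, while their values of $a\cdot z$ differ by at most $4$. So the union satisfies \eqref{eq.cone}, and by (G1) it lies in an intrinsic Lipschitz graph $\Lambda$. The numbers $\beta_2$ increase with the set, so $\Lambda$ does not satisfy $(\mathrm{SGL}_2)$. By Theorem \ref{thm.char}, on one side of $\Lambda$ the problem $(\Di_q)$ is solvable for no $q<\infty$. We saw in Section \ref{sec.dir} that \eqref{eq.rh} implies $(\Di_q)$ for $q>p'$, so \eqref{eq.rh} fails on that side.\hfill$\square$

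\appendix

\section{Proofs of auxiliary results}\label{sec.app}

\subsection{The sides of an intrinsic Lipschitz graph are chord-arc}\label{sec.graph}
Write $x^s=x\cdot(sa,0)$. By (G1), the sets $\Omega^\pm=\{\xi^s:\xi\in\Lambda,\ \pm s>0\}$ are open, and Definition \ref{def.cad}(a) holds. If $\xi,\zeta\in\Lambda$ and $\rho=d(\xi^s,\zeta)$, then \eqref{eq.cone} gives $|s|-\rho\leq\lambda(|s|+\rho)$. Hence $\dist(\xi^s,\Lambda)\approx|s|$, which gives (b). For (c), let $x,y\in\Omega^+$ and $R=d(x,y)$. The group law gives $d(x^s,y^s)\lesssim R+\sqrt{Rs}$. If $s=CR$ with $C$ large, this is much smaller than $\delta(x^s)$. So we may go from $x$ to $x^s$ along a line, then to $y^s$ along a short horizontal curve, and then to $y$ along a line.

\subsection{Proof of Lemma \ref{lm.sgl}}\label{sec.bp}
Given a cube $S_0$, (G4) provides a graph $\Lambda$ with $\sigma(S_0\cap\Lambda)\gtrsim\sigma(S_0)$. Let $\rho=\dist(\cdot,\Lambda)$, and let $\beta_1^\Lambda$ denote the $\beta$ numbers of $\Lambda$. Fix $\zeta\in\Sigma\cap\Lambda$, $r>0$ and a normalized affine function $P$. For $y\in\Delta(\zeta,r)\setminus\Lambda$, let $P_*(y)$ be the infimum of $|P|$ on $\Lambda\cap B(y,2\rho(y))$. Then $|P(y)|\leq P_*(y)+2\rho(y)$. Vitali's lemma, applied to the balls $B(y,2\rho(y))$, and the Ahlfors regularity of both sets give
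\[
\sigma(\{P_*>s\})\lesssim\m H^{Q-1}\big(\Lambda\cap B(\zeta,3r)\cap\{|P|>s\}\big),\qquad s>0.
\]
Therefore
\[
\beta_1(\zeta,r)\lesssim\beta_1^\Lambda(\zeta,3r)+\tau(\zeta,r),\qquad\tau(\zeta,r)=r^{-Q}\int_{\Delta(\zeta,r)}\rho\,d\sigma\lesssim1.
\]
Let $R=10\ell(S_0)$. Since $d(\zeta,y)\geq\rho(y)$ for $\zeta\in\Lambda$, Fubini's theorem gives
\[
\int_{S_0\cap\Lambda}\int_0^R\tau(\zeta,r)\frac{dr}r\,d\sigma(\zeta)\lesssim\int_{\Delta(\xi_{S_0},2R)\setminus\Lambda}\rho(y)\int_{\rho(y)}^\infty\frac{dr}{r^2}\,d\sigma(y)\lesssim\sigma(S_0).
\]
With (G2) and Chebyshev's inequality, we get $\int_0^R\beta_1(\zeta,r)^2\,dr/r\lesssim1$ on half of $S_0\cap\Lambda$. Lemma \ref{lm.jn} completes the proof.\hfill$\square$

\subsection{Proof of Lemma \ref{lm.normal}}\label{sec.normal}
As $s\to0$, the functions $\one_\Omega\min\{1,\delta/s\}$ converge to $\one_\Omega$. By \eqref{eq.layer}, $\nabla\one_\Omega$ is a measure supported on $\Sigma$, with total variation $\lesssim r^{Q-1}$ on $B(\xi,r)$. So $\nabla\one_\Omega=\nu\sigma$ with $\nu$ bounded. As $|\Sigma|=0$, this gives \eqref{eq.gauss}.

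To construct $\psi_x$, translate and dilate so that $\hat x=0$ and $\delta(x)=1$. Let $\varphi\in C_c^\infty(B(0,s))$ be non-negative with integral $1$, and put
\[
f(y)=\int\varphi(w)\one_\Omega(w^{-1}y)\,dw,\qquad\text{so that}\qquad\nabla f(y)=\int\varphi(y\zeta^{-1})\,\nu(\zeta)\,d\sigma(\zeta).
\]
For $\|y\|\leq1$ and $\|w\|<s<1$ we have $d(w^{-1}y,y)\lesssim\sqrt s$. If $s$ is small in terms of $C_0$, then $f$ takes the values $1$ and $0$ at the centers of the two balls of Definition \ref{def.cad}(b) in $B(0,1)$. Hence $|\nabla f(y_*)|\gtrsim1$ at some $y_*$ with $\|y_*\|\lesssim1$. Since $\nu$ is bounded, $\int\varphi(y_*\zeta^{-1})\,d\sigma(\zeta)\approx1$. So a bounded multiple of $\zeta\mapsto\varphi(y_*\zeta^{-1})$ is the required bump. For measurability, use a single bump on each cell of a Borel partition of $\Omega$ subordinate to a Whitney covering.\hfill$\square$

\subsection{Proof of Lemma \ref{lm.sq}}\label{sec.sq}
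The function $\mathsf m$ is bounded, so the kernel $\wt\theta$ of $\wt\Theta$ is admissible, and $\int\wt\theta(x,y)\,d\sigma(y)=0$. By \eqref{eq.adm},
\begin{equation}\label{eq.half}
|\wt\theta(x,y)-\wt\theta(x,y')|\lesssim\Big(\frac{d(y,y')}{\delta(x)}\Big)^{1/2}\big(\kappa_x(y)+\kappa_x(y')\big).
\end{equation}
Put $\kappa'_x(y)=\delta(x)^{1/2}d(x,y)^{1/2-Q}$, so that $\kappa_x\leq\kappa'_x$ on $\Sigma$. Let $\delta(w)\leq\delta(x)$. Subtracting $\wt\theta(x,\hat w)$, and using \eqref{eq.half} and $\kappa_x'(\hat w)\lesssim\int\kappa'_x\kappa'_w\,d\sigma$, we get
\[
\Big|\int\wt\theta(x,y)\,\wt\theta(w,y)^T\,d\sigma(y)\Big|\lesssim\Big(\frac{\delta(w)}{\delta(x)}\Big)^{1/2}\int\kappa'_x\kappa'_w\,d\sigma.
\]
We have $\int\kappa'_x\,d\sigma\lesssim1$, and by \eqref{eq.layer}, $\int_{\{s\leq\delta<2s\}}\kappa'_x(y)\,dx/\delta(x)\lesssim1$ for every $s>0$. Schur's test, applied to $\wt\Theta\wt\Theta^*$, therefore gives
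\begin{equation}\label{eq.L2}
\int_\Omega|\wt\Theta f|^2\,\frac{dx}\delta\lesssim\|f\|_{L^2(\sigma)}^2.
\end{equation}
For (i), fix $B=B(\xi,r)$. Apply \eqref{eq.L2} to $f\one_{2B}$, and note that $|\wt\Theta(f\one_{\Sigma\setminus2B})|\lesssim\delta/r$ in $B$.

For (ii), $\m Af(\xi)$ is the norm of a linear operator with values in a Hilbert space, and this operator is bounded in $L^2$ by \eqref{eq.L2}. If $\xi\in S$ and $x\in W_S^K$, then $d(x,y)\gtrsim\ell(S)+d(\xi,y)$. So by \eqref{eq.half}, when $d(\xi,y)\geq2d(y,y')$, the difference of its kernels at $(\xi,y)$ and $(\xi,y')$ has norm at most a multiple of
\[
\Big(\sum_{S\ni\xi}\frac{d(y,y')\,\ell(S)}{(\ell(S)+d(\xi,y))^{2Q}}\Big)^{1/2}\lesssim\frac{d(y,y')^{1/2}}{d(\xi,y)^{Q-1/2}}.
\]
This is H\"ormander's condition, and the Calder\'on--Zygmund decomposition gives (ii).\hfill$\square$

\end{document}
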